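\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\om}{\omega}
\newcommand{\de}{\Delta}
\newcommand{\deh}{\hat\Delta}
\newcommand{\Ah}{\hat A}
\newcommand{\Mh}{\hat M}
\newcommand{\ah}{\hat a}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newenvironment{demo}{\medskip\noindent{\bf Proof:}\ }{\hfill\rule{2mm}{2mm}\bigskip\par}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\begin{document}

\begin{center}
{\large\bf Locally compact quantum groups arising from multiplicative unitaries.}

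\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\subsection*{Abstract}
We prove that a multiplicative unitary $V$ comes from a locally compact quantum group if and only if its two legs are C$^*$-algebras and $V$ is a multiplier of their tensor product. An equivalent condition is that the closure of the algebra $\cC(V)$ of Baaj \& Skandalis is self-adjoint. In particular, every semi-regular multiplicative unitary has Haar weights.

\section*{Introduction.}

In \cite{KVD}, Kustermans \& Van Daele ask for axioms for C$^*$-algebraic quantum groups which are simple, cover the examples and allow a duality theory. They single out the existence of the Haar weight as the hardest point. The definitions that were adopted later \cite{KV1,MNW} postulate this weight. Its existence is a theorem for
\begin{itemize}
\item locally compact groups and their duals,
\item compact quantum groups \cite{W1} and discrete quantum groups \cite{VD1}.
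\end{itemize}
For other quantum groups it is constructed case by case, see for instance \cite{VD2,W3,DJM}.

\medskip

The main approach without weights is due to Baaj \& Skandalis \cite{BS}. It starts from a multiplicative unitary, that is, a unitary $V$ on $H\ot H$ with $V_{12}V_{13}V_{23}=V_{23}V_{12}$. Writing $\Sigma$ for the flip and $[\,\cdot\,]$ for the closed linear span, one gets three algebras
$$A=[(\om\ot\io)(V)],\qquad \Ah=[(\io\ot\om)(V)],\qquad \cC(V)=\{(\io\ot\om)(\Sigma V)\},$$
where $\om$ runs through $B(H)_*$. The first two are the legs of $V$. The pentagon equation alone does not produce a quantum group \cite{BSV}, and several extra conditions are in use:
\begin{itemize}
\item $V$ is regular if $[\cC(V)]$ is the algebra of compact operators \cite{BS}. It is semi-regular if $[\cC(V)]$ contains that algebra. Baaj \cite{B} introduced the second notion because quantum $E(2)$ is not regular.
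\item $V$ is manageable \cite{W2}, or more generally modular \cite{SW}, if it comes with unbounded operators that encode the polar decomposition of the antipode.
\item $V$ is well-behaved \cite{Tim} if it has the C$^*$-algebraic properties that regular and modular unitaries share. In particular, $A$ and $\Ah$ are then C$^*$-algebras and $V\in M(\Ah\ot A)$.
\end{itemize}
Baaj, Skandalis \& Vaes \cite{BSV} asked how semi-regularity and manageability are related. They showed that the regular representation of a locally compact quantum group, which is always manageable, need not be semi-regular. They also showed that in this case $[\cC(V)]$ is always a C$^*$-algebra.

\medskip

The purpose of this paper is to prove that this last property, and equally well-behavedness, characterizes locally compact quantum groups.

\medskip\noindent{\bf Main theorem.}
{\it For a multiplicative unitary $V$ on a separable Hilbert space $H$, the following are equivalent.
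\begin{enumerate}
\item $[\cC(V)]$ is self-adjoint.
\item $A$ and $\Ah$ are self-adjoint and $V\in M(\Ah\ot A)$.
\item The amplification of $V$ to $H\ot\ell^2$ is modular.
\item $V=(\hat\pi\ot\pi)(V_0)$, where $V_0$ is the right regular representation of a locally compact quantum group and $\hat\pi,\pi$ are faithful normal representations on $H$ of the von Neumann algebras generated by its legs.
\end{enumerate}
These conditions hold if $V$ is semi-regular.}

\medskip

So the pentagon equation and one self-adjointness condition form a complete system of axioms, in which no weight, antipode or unbounded operator occurs. We do not know whether the multiplier condition can be dropped from 2.

\medskip

Section 1 collects consequences of the pentagon equation, obtained by the methods of \cite{BS,B}. The central step is in section 2. There we use Riesz theory and a lemma of Lomonosov \cite{L} to find many slices of $V$ whose adjoints are again slices of $V$. In section 3 this gives the polar decomposition of the antipode, by the technique of closed antilinear operators of \cite{KVD,KV1}.

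In sections 4 and 5 we construct the Haar weights. As in the classical passage from a quasi-invariant measure to an invariant one, we show that a Radon--Nikodym cocycle is a coboundary. For quantum groups which already have Haar weights, this cocycle is due to Yamanouchi \cite{Y}, see also \cite{BV}. We define it by means of the weight $\Tr(Q\,\cdot\,Q)$ of Woronowicz \cite{W3}. Section 6 completes the proof.

\medskip

We use the following conventions. Hilbert spaces are non-zero and separable, and inner products are linear in the first variable. We write $B_0(H)$ for the compact operators and $\chi$ for the flip of algebras. Tensor products are the minimal or the von Neumann algebraic ones, according to the context. The amplification of $V$ to $H\ot K$ is $V_{13}$, acting on $(H\ot K)\ot(H\ot K)$.

A vector $\xi$ is regarded as an operator from $\mathbb C$ to $H$, so $\xi\eta^*$ has rank one. The operator $\xi_i$ inserts $\xi$ as the $i$-th leg, and $\xi_i^*$ removes that leg. For $B\subseteq B(H)$ we put
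$$H\ot B=[\xi\ot b\mid \xi\in H,\ b\in B]\subseteq B(H,H\ot H),$$
and similarly for $B\ot H$. A trace class operator $s$ is identified with the functional $\Tr(s\,\cdot\,)$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The results that we quote are stated in the appendix.

\medskip

Finally, we recall the definition from \cite{KV2}. A locally compact quantum group is a von Neumann algebra $M$ with a unital normal coassociative $^*$-homomorphism $\de:M\to M\ot M$ and two normal semifinite faithful (n.s.f.) weights $\varphi,\psi$ such that, for all $\om\in M_*^+$ and $x\in M^+$,
\begin{enumerate}
\item $\varphi((\om\ot\io)\de(x))=\om(1)\varphi(x)$ whenever $\varphi(x)<\infty$,
\item $\psi((\io\ot\om)\de(x))=\om(1)\psi(x)$ whenever $\psi(x)<\infty$.
\end{enumerate}

\section{Multiplicative unitaries with continuous legs.}

In this section we fix a multiplicative unitary $V$ and introduce the hypothesis under which we work. We then check that it follows from each of the first two conditions of the main theorem, and from semi-regularity.

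\medskip

For $\phi\in B(H)_*$ and vectors in $H$, put $L(\phi)=(\phi\ot\io)(V)$ and
$$a(\xi,u)=\xi_1^*Vu_1=L(u\xi^*),\qquad \ah(\zeta,\eta)=\zeta_2^*V\eta_2,\qquad c(\xi,\eta)=\eta_2^*V^*\xi_1 .$$
These operators are total in $A$, $\Ah$ and $[\cC(V)]^*$ respectively. Since $V$ is unitary, these three algebras and their adjoints act non-degenerately. For $x\in B(H)$ we put
$$\de(x)=V(x\ot1)V^*,\qquad \deh(x)=V^*(1\ot x)V .$$
The pentagon equation reads $(\io\ot\de)(V)=V_{12}V_{13}$, or $(\deh\ot\io)(V)=V_{13}V_{23}$. In particular,
\begin{equation}\label{prod}
L(\phi)L(\phi')=L((\phi\ot\phi')\deh).
\end{equation}
The dual unitary $V'=\Sigma V^*\Sigma$ is again multiplicative. Passing to $V'$ replaces $A,\Ah,\cC(V)$ by $\Ah^*,A^*,\cC(V)^*$.

\begin{lemma}\label{pent}
We have
\begin{enumerate}
\item $V^*(c(\xi,\eta)\ot1)V=\eta_2^*V_{23}V_{12}^*\xi_1$,
\item $V(1\ot c(\xi,\eta))V^*=\eta_3^*V_{23}^*V_{12}\xi_2$,
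\item $[\de(A^*)\xi_1\mid\xi\in H]=H\ot A^*$ and $[\deh(\Ah^*)\xi_1\mid\xi\in H]=H\ot\Ah^*$,
\item $\de(a(\xi,u))\eta_1=(c(\xi,\eta)^*\ot1)Vu_1$,
\item $V(H\ot A)=[(c(\xi,\eta)\ot1)Vu_1\mid\xi,\eta,u\in H]$.
\end{enumerate}
\end{lemma}
\begin{demo}
The left hand sides of 1 and 2 are $\eta_2^*V_{13}^*V_{12}^*V_{23}\xi_1$ and $\eta_3^*V_{12}V_{23}^*V_{13}^*\xi_2$, so both formulas are the pentagon equation. For 3, write
\begin{align*}
\de(a(\eta,u)^*)\xi_1&=u_1^*V_{13}^*\,(V^*(\eta\ot\xi))_{12},\\
\deh(\ah(\zeta,\eta)^*)\xi_1&=\eta_3^*V_{23}^*\,(V^*(\xi\ot\zeta))_{13}.
\end{align*}
The vectors in brackets are total in $H\ot H$. So they can be replaced by elementary tensors without changing the closed span. Both sides of 4 equal $\xi_1^*V_{12}V_{13}u_1\eta_2$. Finally,
$$V(\alpha\ot a(\eta,\beta))=\eta_2^*V_{13}V_{23}\alpha_1\beta_2=\eta_2^*V_{12}^*V_{23}\,(V(\alpha\ot\beta))_{12},$$
and replacing $V(\alpha\ot\beta)$ by $\xi\ot u$ gives 5.
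\end{demo}

\begin{definition}
We say that $V$ has continuous legs if $A$ and $\Ah$ are self-adjoint and
$$V(H\ot A)=H\ot A,\qquad V(\Ah\ot H)=\Ah\ot H .$$
\end{definition}

This property passes to $V'$. By non-degeneracy, it holds when $A$ and $\Ah$ are self-adjoint and $V\in M(\Ah\ot A)$.

\begin{proposition}\label{sa}
If $[\cC(V)]$ is self-adjoint, then $V$ has continuous legs.
\end{proposition}
\begin{demo}
By lemma \ref{pent}.1,
$$\alpha_1^*V^*(c(\xi,\eta)\ot1)V\zeta_1=a(\eta,\alpha_1^*V^*(\xi\ot\zeta)).$$
So $A$ is the closed span of the first leg slices of $V^*([\cC(V)]^*\ot1)V$, and it is self-adjoint. Now parts 5, 4 and 3 of the lemma give
$$V(H\ot A)=[(c(\xi,\eta)^*\ot1)Vu_1]=[\de(A)\eta_1]=H\ot A .$$
The statements about $\Ah$ follow by passing to $V'$.
\end{demo}

The next result belongs to the theory of Baaj \cite{B}. We include a proof.

\begin{proposition}\label{semi}
If $V$ is semi-regular, then $[\cC(V)]$ is self-adjoint.
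\end{proposition}
\begin{demo}
Put $B=[\cC(V)]^*$. Let $B'$ be the closed span of the operators $\alpha_1^*V(1\ot k)V^*\beta_1$ with $k$ compact. For $k=\zeta\eta^*$ this operator is $c(\alpha,\zeta)^*c(\beta,\eta)$, so $B'=[B^*B]$. Lemma \ref{pent}.2 gives
$$\alpha_1^*V(1\ot c(\xi,\eta))V^*=\eta_2^*V^*(c(\alpha,\xi)^*\ot1).$$
Multiplying on the right by $\beta_1$ gives an element of $B$. Since $B_0(H)\subseteq B$, we get $B'\subseteq B$.

Multiply instead by $V(1\ot k)V^*\beta_1$. Because $c(\xi,\eta)k$ is compact, we find
$$\eta_2^*V^*(b\ot1)V(1\ot k)V^*\beta_1\in B'\qquad(b\in B^*).$$
The choice $b=\xi\alpha^*$ shows that $BB'\subseteq B'$. Hence $B\subseteq[BB^*B]\subseteq B'$. So $B=B'$, which is self-adjoint.
\end{demo}

From now on, until section 6, we assume that $V$ has continuous legs.

\section{A family of operators which are compact in two norms.}

Let $F\subseteq A$ be the range of $L$. Both $F$ and $F^*$ are dense in $A$, and in this section we show that $F\cap F^*$ is dense. We will obtain its elements from eigenvectors of compact operators.

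Convolution operators preserve both $F$ and $F^*$, but they become compact only after a cut-off. Multiplication by an element of $F$ is not known to preserve $F^*$, so it cannot serve as a cut-off. We get around this by adding a second leg.

\medskip

Put $\cX=B_0(H)\ot A$, so that $V\cX=\cX V=\cX$. Let $\cT$ be the Banach space of trace class operators on $H\ot H$. The formula
$$\Lambda_0(k\ot s)=k\ot L(s)$$
defines a contraction $\Lambda_0:\cT\to\cX$ with dense range. Indeed, for $\kappa,\lambda\in H\ot H$, the operator $\Lambda_0(\kappa\lambda^*)$ is $\lambda_{42}^*V_{23}\kappa_{12}$, acting from the legs $4,3$ to the legs $1,3$. Slicing the first leg shows that, for $b\in B(H\ot H)$,
\begin{equation}\label{slices}
\begin{aligned}
\Lambda_0((k\ot s)b)&=(k\ot1)\,(\io\ot s\ot\io)(b_{12}V_{23}),\\
\Lambda_0(b(k\ot s))&=(\io\ot s\ot\io)(V_{23}b_{12})\,(k\ot1).
\end{aligned}
\end{equation}

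\begin{definition}
We define $\Lambda:\cT\to\cX$ by $\Lambda(t)=\Lambda_0(tV_{21})V$, and we put $\cS=\Lambda(\cT)\cap\Lambda(\cT)^*$.
\end{definition}

The map $\Lambda$ has dense range. By (\ref{slices}),
\begin{equation}\label{lam}
\Lambda(k\ot s)=(k\ot1)\de(L(s))V=(k\ot1)V(L(s)\ot1).
\end{equation}

A lift of a bounded operator $\Phi$ on $\cX$ is a bounded operator $\tilde\Phi$ on $\cT$ with $\Phi\Lambda=\Lambda\tilde\Phi$. Consider a Hilbert space $K$ and bounded operators $P,P'$ from $H\ot H$ to $K\ot H\ot H$. The pair $(P,P')$ defines the operator
$$t\mapsto(\Tr\ot\io\ot\io)(PtP'^*)$$
on $\cT$, of norm at most $\|P\|\,\|P'\|$. To compose two such operators, one composes the $P$'s and the $P'$'s and tensors the spaces $K$.

We give $K$ the leg number $0$. With $K=H$, we use the two maps
\begin{itemize}
\item $J_\beta:v\mapsto V(v\ot\beta)$, from leg $2$ to the legs $0,2$,
\item $J'_\xi:v\mapsto V^*(\xi\ot v)$, from leg $1$ to the legs $1,0$.
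\end{itemize}

\begin{lemma}\label{table}
Let $a=a(\alpha,\beta)$ and $c=c(\xi,\eta)$. Let $\om$ be a vector functional and put $\ah=(\io\ot\om)(V)$. The following operators preserve $\cX$ and have the indicated lifts.
$$\begin{array}{lll}
& P & P'\\[1mm]
\Phi_1(x)=(a^*\ot1)x & a_1^* & 1\\
\Phi_2(x)=x(a\ot1) & J_\beta & J_\alpha\\
\Phi_3(x)=V^*(c\ot1)V\,x & V_{02}J'_\xi & V_{02}V_{01}\eta_0\\
\Phi_4(x)=x\,V^*(c^*\ot1)V & 1 & V_{21}c_1V_{21}^*\\
\Phi_5(x)=(\io\ot\om\ot\io)(\io\ot\de)(x) & 1 & \ah_1^*\\
\Phi_6(x)=(\io\ot\io\ot\om)(V_{13}(\io\ot\de)(x)V_{13}^*)\quad & \deh(\ah) & 1
\end{array}$$
\end{lemma}
\begin{demo}
The $\Phi_i$ are bounded on $B(H\ot H)$. So they preserve $\cX$ once the relations $\Phi_i\Lambda=\Lambda\tilde\Phi_i$ are proved. For $i=1,2,5$ these follow from (\ref{lam}), together with (\ref{prod}) for $i=2$ and $(\io\ot\de)(V)=V_{12}V_{13}$ for $i=5$.

For $i=3,4,6$ we first work with the map $t\mapsto\Lambda_0(t)V$. If $(P,P')$ is a lift with respect to this map, then $(P,V_{21}P'V_{21}^*)$ is a lift with respect to $\Lambda$. Take $t=k\ot s$ with $k=vv'^*$.

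By lemma \ref{pent}.1,
$$V^*(c\ot1)V(k\ot1)=\Lambda_0\bigl(V^*(\xi\ot v)\,(v'\ot\eta)^*\bigr).$$
Multiply on the right by $1\ot L(s)$ and use (\ref{prod}). This gives the pair $(V_{02}J'_\xi,V_{02}\eta_0)$ for $\Phi_3$, and $V_{21}V_{02}V_{21}^*=V_{02}V_{01}$.

For $\Phi_4$, the pair is clearly $(1,c_1)$. Finally,
\begin{align*}
\Phi_6(\Lambda_0(t)V)&=(\io\ot\io\ot\om)\bigl(V_{13}(k\ot\de(L(s)))\bigr)\,V\\
&=(\io\ot s\ot\io)(V_{23}\deh(\ah)_{12})\,(k\ot1)\,V,
\end{align*}
which is $\Lambda_0(\deh(\ah)t)V$ by (\ref{slices}).
\end{demo}

Let $\cA$ be the algebra of operators on $\cX$ generated by all the $\Phi_i$. Every element of $\cA$ has a lift. Put $\overline\Phi(x)=\Phi(x^*)^*$. This operation exchanges the types 1 and 2, exchanges the types 3 and 4, and preserves the types 5 and 6. So it preserves $\cA$. It follows that $\cS$ is invariant under $\cA$.

In the words below, each letter has its own arbitrary parameters. We first look at compactness on $\cX$.

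\begin{lemma}\label{cX}
Every word $\Phi_5\Phi_3\Phi_1\Phi_4\Phi_2$ is compact on $\cX$. Moreover, $\cA x$ is dense in $\cX$ for every non-zero $x\in\cX$.
\end{lemma}
\begin{demo}
By lemma \ref{pent}.3 and the continuity of the legs,
\begin{equation}\label{cut}
[(A\ot1)V^*\xi_1\mid\xi\in H]=V^*[\de(A)\xi_1\mid\xi\in H]=H\ot A .
\end{equation}
The word maps $x$ to $\Phi_5(mxm'^*)$, where $m$ and $m'$ have the form
$$V^*(c(\xi,\eta)\ot1)V(a^*\ot1)=\eta_2^*V_{23}\,(V^*(\xi\ot a^*)\ot1).$$
Since $V^*(H\ot A)=H\ot A$, these elements have the same closed span as the elements $\xi_1\eta_1^*V(a^*\ot1)$. By (\ref{cut}), that span is $\cX$.

So for both statements we may take $m,m'$ of the form $k\ot b$, with $k$ of rank one and $b\in A$. Then
$$\Phi_5(mxm'^*)=k'\ot Z^*(y\ot1)Z' .$$
Here $k'$ has rank one, $y$ is a first leg slice of $x$, and $Z,Z'$ have the form $(b^*\ot1)V^*\xi_1$. By (\ref{cut}), $Z$ and $Z'$ belong to $H\ot A$. Hence this map is a norm limit of maps of finite rank.

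If $x\ne0$, choose the slice $y$ to be non-zero. The elements $Z,Z'$ are total in $H\ot A$, so the elements $Z^*(y\ot1)Z'$ are total in $A$.
\end{demo}

Now we turn to compactness on $\cT$. Call $P:H\ot H\to K\ot H\ot H$ tight if it is a norm limit of finite sums $\sum P_j\ot\kappa_j$, with $P_j:H\ot H\to K$ bounded and $\kappa_j\in H\ot H$. A composition is tight as soon as one of its factors is tight. If $P$ and $P'$ are both tight, the pair $(P,P')$ defines a compact operator on $\cT$.

\begin{lemma}\label{cT}
Every word $(\Phi_2\Phi_6\Phi_3\Phi_1)(\Phi_5\Phi_4\Phi_2\Phi_4)$ has a compact lift.
\end{lemma}
\begin{demo}
Tight operators form a closed subspace. So we may replace any part of a product by the members of a family whose closed span contains it.

For the first bracket we have $P=J_\beta\,\deh(\ah)\,V_{02}\,J'_\xi\,a_1^*$. We proceed in three steps.
\begin{itemize}
\item We have $J'_\xi a^*=V^*(\xi\ot a^*)\in H\ot A$. So we may assume that this factor puts a fixed vector $v$ in leg 1. The factor $V_{02}$ does not touch that leg.
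\item By lemma \ref{pent}.3, we may replace $\deh(\ah)v_1$ by $v'\ot\ah'$ with $\ah'\in\Ah$.
\item We have $J_\beta\ah'=V(\ah'\ot\beta)\in\Ah\ot H$. So we may assume that this factor puts a fixed vector in leg 2.
\end{itemize}
Hence $P$ is tight.

For the second bracket we have $P'=\ah_1^*\,C\,J_\alpha\,C'$, where $C$ and $C'$ have the form $V_{21}c_1V_{21}^*$. By lemma \ref{pent}.2,
\begin{align*}
(1\ot\ah^*)V(1\ot c(\xi,\eta))V^*&=(V(\ah\ot\eta))_{23}^*\,V_{12}\xi_2,\\
\zeta_2^*\,V(1\ot c(\xi,\eta))V^*&=(V(\zeta\ot\eta))_{23}^*\,V_{12}\xi_2 .
\end{align*}
We apply these formulas with the two legs flipped.
\begin{itemize}
\item Since $V(\ah\ot\eta)\in\Ah\ot H$, the first formula allows us to replace $\ah_1^*C$ by $Z\zeta_1^*$, with $Z:H\to H\ot H$ bounded.
\item The operator $\zeta_1^*$ commutes with $J_\alpha$. By the second formula, we may replace $\zeta_1^*C'$ by $\ah'\,\zeta_1'^*$ with $\ah'\in\Ah$.
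\item We are left with $Z\,(J_\alpha\ah')\,\zeta_1'^*$. As $J_\alpha\ah'\in\Ah\ot H$, we may assume that $Z$ is applied to a fixed vector.
\end{itemize}
Hence $P'$ is tight. So both members of the pair of the whole word are tight.
\end{demo}

The next lemma explains why we need both kinds of compactness.

\begin{lemma}\label{riesz}
If $\Theta$ is compact on $\cX$ and has a compact lift $\tilde\Theta$, then every fixed vector of $\Theta$ belongs to $\Lambda(\cT)$.
\end{lemma}
\begin{demo}
For large $n$, the space $\cX$ is the topological direct sum of the kernel and the range of $(1-\Theta)^n$, and this kernel is finite dimensional. The same holds for $\cT$ and $\tilde\Theta$. The map $\Lambda$ respects the two decompositions and has dense range. So it maps the kernel of $(1-\tilde\Theta)^n$ onto the kernel of $(1-\Theta)^n$.
\end{demo}

\begin{theorem}\label{dense}
The space $\cS$ is dense in $\cX$, and $F\cap F^*$ is dense in $A$.
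\end{theorem}
\begin{demo}
Let $\cA_0$ be the ideal of those elements of $\cA$ which are compact and have a compact lift. For each of the six types and each $x\ne0$, some operator of that type does not kill $x$. This follows from non-degeneracy for the types 1 to 4, and from the injectivity of $\de$ for the types 5 and 6. So the parameters in any word can be chosen to make it non-zero. By lemmas \ref{cX} and \ref{cT}, there is a non-zero $\Theta_0\in\cA_0$.

By the density statement in lemma \ref{cX}, there is $\Phi\in\cA$ such that $\Theta_1=\Theta_0\Phi\overline{\Theta_0}$ is non-zero. Lomonosov's lemma (A1) gives $\Phi'\in\cA$ and $x\ne0$ such that $\Theta=\Phi'\Theta_1$ fixes $x$. Then $\overline\Theta$ fixes $x^*$.

Both $\Theta$ and $\overline\Theta$ belong to $\cA_0$. So $x\in\cS$ by lemma \ref{riesz}. Hence $\cS$ contains the dense subspace $\cA x$.

For $t\in\cT$ and $\xi,\eta\in H$, equation (\ref{prod}) gives
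\begin{equation}\label{func}
\xi_1^*V\Lambda(t)V^*\eta_1=L(\phi),\quad\mbox{where}\quad \phi(y)=\Tr\bigl(\deh(y)\,tV_{21}\,(\eta\xi^*\ot1)\bigr).
\end{equation}
It is enough to check this when $tV_{21}$ is an elementary tensor. So the first leg slices of $V\cS V^*$ belong to $F\cap F^*$. They are total in $A$, because $V\cS V^*$ is dense in $\cX$.
\end{demo}

\section{The polar decomposition of the antipode.}

In this section we turn theorem \ref{dense} into two closed antilinear operators, which implement the antipodes of the two legs. Their polar decompositions show that an amplification of $V$ is modular.

\medskip

Put $M=A''$ and $\Mh=\Ah''$. Then $V\in\Mh\ot M$, and $\de$ and $\deh$ restrict to comultiplications on $M$ and $\Mh$. We regard $L$ as an injective map on $\Mh_*$. Put $\Mh_*^\sharp=L^{-1}(F\cap F^*)$, and define an involution on this space by $L(\phi^\sharp)=L(\phi)^*$.

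For $\ah=(\io\ot\om)(V)$, the pentagon equation gives
$$L(\phi(\,\cdot\,\ah))=(\io\ot\om)\de(L(\phi)),\qquad L(\phi(\ah\,\cdot\,))=(\om\ot\io)\de(L(\phi)).$$
So both operations preserve $\Mh_*^\sharp$, and
\begin{equation}\label{sharp}
\phi(\,\cdot\,\ah(\zeta,\eta))^\sharp=\phi^\sharp(\,\cdot\,\ah(\eta,\zeta)).
\end{equation}

\begin{lemma}
The space $\Mh_*^\sharp$ is norm dense in $\Mh_*$.
\end{lemma}
\begin{demo}
By the remarks above, its annihilator is a $\sigma$-weakly closed ideal $\Mh(1-z)$, with $z$ a central projection. By (\ref{prod}), $\Mh_*^\sharp$ is an algebra for the convolution product, and so is its closure. Hence $\deh(1-z)(z\ot z)=0$, that is,
$$(1\ot(1-z))\,V\,(z\ot z)=0.$$
Slicing with $\Mh_*^\sharp$ gives $(1-z)(F\cap F^*)z=0$. By theorem \ref{dense}, $z$ commutes with $A$. So $1\ot z$ commutes with $V$ and $\deh(z)=1\ot z$.

Take $\beta\in(1-z)H$, $\alpha\in H$ and $x\in\cS$. Then $x(a(\alpha,\beta)\ot1)\in\cS$. By lemma \ref{table}, this element is $\Lambda(t)$ for some $t$ with $(1\ot z)t=0$, because $(1\ot z)J_\beta=J_{z\beta}=0$.

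The functionals in (\ref{func}) then belong to $\Mh_*^\sharp$ and vanish on $\Mh z$. So they are zero, and $\Lambda(t)=0$. As $\cS$ is dense, $a(\alpha,\beta)=0$ for all $\alpha$. Hence $\beta=0$ and $z=1$.
\end{demo}

We now replace $V$ by its amplification to $H\ot\ell^2$, keeping the same notation. This does not change $(M,\de)$ or $(\Mh,\deh)$. By an involution we mean a closed densely defined antilinear operator which maps its domain into itself and whose square is the identity there. The adjoint of an involution is an involution.

\begin{proposition}\label{G}
There are involutions $\hat G$ and $G$ on $H$ such that
\begin{align}
\langle V(u\ot\eta),\xi\ot\zeta\rangle&=\langle \hat G^*\xi\ot\eta,V(\hat Gu\ot\zeta)\rangle,\label{G1}\\
\langle V(u\ot\eta),\xi\ot\zeta\rangle&=\langle u\ot G^*\zeta,V(\xi\ot G\eta)\rangle,\label{G2}
\end{align}
whenever the vectors lie in the domains of the operators applied to them.
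\end{proposition}
\begin{demo}
Choose a dense sequence $(\phi_n)$ in $\Mh_*^\sharp$ which is stable under $\sharp$. Each $\phi_n$ satisfies $|\phi_n(y)|^2\le\om_n(yy^*)$ for some $\om_n\in\Mh_*^+$. Let $v$ be the cyclic vector in the GNS-space of a convergent sum of strictly positive multiples of the $\om_n$. For $u$ in that space, put $\phi_u=\langle\,\cdot\,u,v\rangle$. The map $u\mapsto\phi_u$ is bounded and injective, and its range contains every $\phi_n$.

Define $\hat G$ by $\phi_{\hat Gu}=\phi_u^\sharp$, on all $u$ for which this makes sense. This is an involution on the closure $K$ of its domain. By (\ref{sharp}), the domain is invariant under every $\ah(\zeta,\eta)$, and
$$\hat G\,\ah(\zeta,\eta)u=\ah(\eta,\zeta)\,\hat Gu .$$
So $K$ is invariant under $\Mh$. The representation of $\Mh$ on $K$ is faithful, because every $\phi_n$ factors through it. Hence its infinite amplification is unitarily equivalent to the representation on $H$. Transport the direct sum of copies of $\hat G$ to $H$. Then
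$$\langle\ah(\zeta,\eta)u,\xi\rangle=\langle\hat G\,\ah(\eta,\zeta)\hat Gu,\xi\rangle=\langle\hat G^*\xi,\ah(\eta,\zeta)\hat Gu\rangle,$$
which is (\ref{G1}).

Apply this result to $V'$, and let $G$ be the adjoint of the involution obtained. This gives (\ref{G2}).
\end{demo}

Write the polar decompositions as $G=IQ^{-1}$ and $\hat G^*=\hat I\hat Q^{-1}$. Then $I$ is an involutive anti-unitary, $Q$ is positive and injective, $G=QI$ and $G^*=IQ$. Equation (\ref{G2}) says that $F$ preserves $D(G)=D(Q^{-1})$ and that
\begin{equation}\label{G3}
G\,L(\phi)\eta=L(\overline\phi)\,G\eta\qquad(\eta\in D(G)).
\end{equation}

\begin{theorem}\label{mod}
We have $(\hat I\ot I)V(\hat I\ot I)=V^*$, and $V$ commutes with $\hat Q\ot Q$. Moreover, $V$ is modular.
\end{theorem}
\begin{demo}
Let $G_0=(\hat I\ot I)(\hat Q\ot Q)^{-1}$. Applying first (\ref{G2}) and then (\ref{G1}), we get
$$\langle V(u\ot\eta),\xi\ot\zeta\rangle=\langle V(\hat G\xi\ot G^*\zeta),\hat G^*u\ot G\eta\rangle .$$
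The algebraic tensor products of the domains are cores. So
$$\langle Vv,w\rangle=\langle G_0^*w,V^*G_0v\rangle\qquad(v\in D(G_0),\ w\in D(G_0^*)).$$
This means that $V^*G_0v\in D(G_0)$ and $G_0V^*G_0v=Vv$. Since $G_0$ is an involution, $V$ and $V^*$ preserve its domain and $G_0=VG_0V$. The uniqueness of the polar decomposition gives the first two claims.

Let $j:H\to\overline H$ be the canonical anti-unitary, and put $\tilde V=(j\ot I)V(j^{-1}\ot I)$. Then (\ref{G2}) becomes
$$\langle V(u\ot\eta),\xi\ot\zeta\rangle=\langle\tilde V(\overline\xi\ot Q^{-1}\eta),\overline u\ot Q\zeta\rangle .$$
Together with the commutation relation, this is the definition of modularity in \cite{SW}.
\end{demo}

For $x\in B(H)$, put $\tau_t(x)=Q^{2it}xQ^{-2it}$ and $R(x)=Ix^*I$. Define $\hat\tau_t$ and $\hat R$ in the same way. The theorem says that $V$ is fixed by $\hat\tau_t\ot\tau_t$ and by $\hat R\ot R$. So $\tau_t$ and $R$ preserve $F$ and $M$. From $(\io\ot\de)(V)=V_{12}V_{13}$ we get, on $M$,
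$$\de\tau_t=(\tau_t\ot\tau_t)\de,\qquad \de R=\chi(R\ot R)\de .$$

We will need two more unitaries that implement $\de$. The first is
$$Y=\chi((R\ot R)(V))\in M\ot B(H).$$
The formula for $\de R$ gives
\begin{equation}\label{Y}
\de(x)=Y^*(1\ot x)Y\quad(x\in M),\qquad(\de\ot\io)(Y)=Y_{13}Y_{23}.
\end{equation}
The second is obtained by the device of So\l tan \& Woronowicz \cite{SW}.

\begin{lemma}\label{W}
After a further amplification, we may assume that there is a unitary $W\in B(H)\ot M$ which commutes with $Q\ot Q$ and satisfies $W(x\ot1)W^*=\de(x)$ for $x\in M$.
\end{lemma}
\begin{demo}
On $L^2(\R)$, let $Q_1^{it}$ be the translation by $t$ and $I_1$ the complex conjugation. Then $G_1=I_1Q_1^{-1}$ is an involution. Amplify $V$ to $L^2(\R)\ot H$ and tensor $G$ and $\hat G$ with $G_1$. The relations (\ref{G1}) and (\ref{G2}) remain true, and $Q$ becomes $Q_1\ot Q$.

Let $W\in L^\infty(\R)\ot B(H)\ot M$ be the function $r\mapsto(\tau_{r/2}\ot\tau_{r/2})(V)$. Each of its values implements $\de$. Conjugation by $(Q_1\ot Q\ot Q_1\ot Q)^{it}$ replaces $W(r)$ by $(\tau_{t/2}\ot\tau_{t/2})(W(r-t))$, which is $W(r)$.
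\end{demo}

We make this assumption in the next two sections.

\section{An operator valued weight.}

For a locally compact quantum group, biduality provides an operator valued weight from $M\ot B(H)$ onto $\de(M)$. In this section we construct a substitute without using Haar weights.

\medskip

For a trace class operator $s$ on $H$, define bounded operators $\Gamma(s)$ and $\Gamma'(s)$ by linear and continuous extension of
$$\Gamma(\eta\xi^*)=\xi_1^*V\eta_2,\qquad\Gamma'(u\zeta^*)=\zeta_2^*Vu_1 .$$
The range of $\Gamma$ is $\cC(V)$, and $\Tr(r\,\Gamma(s))=\Tr(\Gamma'(r)s)$. Let $\cE$ be the space of trace class operators $s$ for which $Q^{-1}s$ is everywhere defined and Hilbert--Schmidt. Then $Q^{-1}\cE$ is dense in the Hilbert--Schmidt operators.

\begin{lemma}\label{U}
There is a unitary $U$ on the Hilbert--Schmidt operators such that $\Gamma(s)=Q\,U(Q^{-1}s)$ for all $s\in\cE$.
\end{lemma}
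\begin{demo}
Send $v\in H\ot H$ to the operator $u\mapsto Iu_1^*v$. This is an anti-unitary onto the Hilbert--Schmidt operators, and it maps $\xi\ot I\eta$ to $\eta\xi^*$. Let $U$ correspond to $V$ under this map. For $\eta\in D(Q^{-1})$, equation (\ref{G3}) gives
$$\Gamma(\eta\xi^*)u=a(\xi,u)\eta=QI\,u_1^*V(\xi\ot IQ^{-1}\eta).$$
This is the claim for $s$ of rank one. In general, approximate $s$ by $se_n$, where the $e_n$ are projections of finite rank increasing to 1, and use that $Q$ is closed.
\end{demo}

The first part of the next lemma is due to Meyer, Roy \& Woronowicz \cite{MRW}.

\begin{lemma}\label{erg}
\begin{enumerate}
\item If $x\in M$ satisfies $\de(x)=1\ot x$ or $\de(x)=x\ot1$, then $x$ is a scalar.
\item $\cC(V)$ is $\sigma$-weakly dense in $B(H)$.
\end{enumerate}
\end{lemma}
\begin{demo}
1. The two cases are exchanged by $R$. The solutions of $\de(x)=1\ot x$ form a $\tau$-invariant von Neumann algebra, so we may assume that $x$ is analytic. Let $y$ be the bounded extension of $Q^{-1}xQ$. Since $V(x\ot1)=(1\ot x)V$, the element $x$ commutes with $\cC(V)$. By lemma \ref{U}, $yb=bx$ for every Hilbert--Schmidt operator $b$. So $x$ is a scalar.

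2. Suppose that $\langle(\,\cdot\,\ot1)u,\zeta\rangle$ vanishes on $\cC(V)$, where $u,\zeta\in H\ot\ell^2$. Let $p$ be the projection onto $[(\cC(V)\ot1)u]$, so that $p\zeta=0$. Since $M'\cC(V)\subseteq\cC(V)$, we have $p\in M\ot B(\ell^2)$. Since $\cC(V)$ is an algebra, $(1-p_{23})V_{12}p_{13}=0$. In other words, $(\de\ot\io)(p)\le p_{23}$.

Let $q$ be the image of $p$ under the tensor product of $R$ and the transposition. Then $(\de\ot\io)(q)\le q_{13}$, which gives $(1-q)(\Ah\ot1)q=0$. As $\Ah$ is self-adjoint, $q$ commutes with $\Ah\ot1$. So $(\de\ot\io)(q)=q_{13}$.

By part 1, $q$ and $p$ belong to $1\ot B(\ell^2)$. Then $\cC(V)\ot1$ kills $(1-p)u$, so $pu=u$. Hence the functional is zero.
\end{demo}

Let $h=\Tr(Q\,\cdot\,Q)$. This is an n.s.f.\ weight on $B(H)$ with modular group $\tau$. For $b\in B(H)$, we have $h(b^*b)<\infty$ if and only if there is a Hilbert--Schmidt operator $b'$ with
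$$\Tr(bs)=\Tr(b'Q^{-1}s)\qquad(s\in\cE).$$
In that case $b'$ extends $bQ$ and $h(b^*b)=\|b'\|_2^2$.

For finite values, the next result is essentially the invariance proved in \cite{W3}. We also need it for infinite values.

\begin{lemma}\label{inv}
For every trace class operator $r$ we have $h(\Gamma'(r)^*\Gamma'(r))=h(r^*r)$.
\end{lemma}
\begin{demo}
If $rQ$ has a Hilbert--Schmidt extension $r'$, then $\Tr(\Gamma'(r)s)=\Tr(r'\,U(Q^{-1}s))$ for $s\in\cE$. The equality follows because $U$ is unitary.

It remains to show that the right hand side is finite when the left hand side is. In that case, by lemma \ref{U}, there is a Hilbert--Schmidt operator $r'$ with
\begin{equation}\label{rr}
\Tr(r\,\Gamma(s))=\Tr(r'Q^{-1}\Gamma(s))\qquad(s\in\cE).
\end{equation}
Take $\eta\in D(Q^{-1})$ and $\xi,\xi',\eta'\in H$. With an orthonormal basis $(e_i)$, write
$$V^*(\xi'\ot\xi)=\sum\xi^i\ot e_i,\qquad V(\eta'\ot\eta)=\sum e_i\ot\eta^i .$$
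The operator $s=\sum\eta^i(\xi^i)^*$ is trace class. By the pentagon equation,
$$\Gamma(\eta\xi^*)\Gamma(\eta'\xi'^*)=\xi_1'^*\xi_2^*V_{23}V_{12}\eta'_2\eta_3=\xi_1'^*\xi_2^*V_{12}V_{13}V_{23}\eta'_2\eta_3=\Gamma(s).$$
We have $sv=a(v_1^*V^*(\xi'\ot\xi),\eta')\,\eta$. So (\ref{G3}) gives
$$\|Q^{-1}sv\|\le\|v_1^*V^*(\xi'\ot\xi)\|\,\|\eta'\|\,\|Q^{-1}\eta\|,$$
and therefore $s\in\cE$.

Insert $s$ in (\ref{rr}). The operators $r\,\Gamma(\eta\xi^*)$ and $r'Q^{-1}\Gamma(\eta\xi^*)$ are trace class, and we find that they agree as functionals on $\cC(V)$. By lemma \ref{erg} they are equal. Hence $r=r'Q^{-1}$ on the vectors $a(\xi,u)\eta$. By (\ref{G3}), this extends to the span of $F\,D(Q^{-1})$. That span is dense and invariant under the $Q^{it}$, so it is a core for $Q^{-1}$. Thus $r'$ extends $rQ$.
\end{demo}

It is convenient to work with a von Neumann algebra that may be larger than $M$.

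\begin{definition}
We put $N=\{x\in B(H)\mid\de(x)\in M\ot M\}$. For positive $z$ in $N\ot B(H)$, respectively in $N\ot B(H)\ot B(H)$, we put
$$T(z)=(\io\ot h)(V^*zV),\qquad T_2(z)=(\io\ot h\ot\io)(V_{12}^*zV_{12}).$$
\end{definition}

We have $M\subseteq N$. If $x\in N$ and $\de(x)=x\ot1$, then $x\in M$, so $x$ is a scalar.

\begin{proposition}\label{T}
The maps $T$ and $T_2$ take values in the extended positive parts of $N$ and $N\ot B(H)$. The maps $\de T$ and $(\de\ot\io)T_2$ are n.s.f.\ operator valued weights onto $\de(N)$ and $\de(N)\ot B(H)$. For $x\in N^+$ and $\zeta\in D(Q)$,
\begin{equation}\label{Tx}
T(x\ot\zeta\zeta^*)=(G^*\zeta)_2^*\,\de(x)\,(G^*\zeta)_2 .
\end{equation}
\end{proposition}
\begin{demo}
Write $h_3=\io\ot\io\ot h\ot\io$. We claim that
$$h_3(V_{23}^*\,y_{134}\,V_{23})=h_3(y_{134})\qquad(y\in B(H^{\ot3})^+).$$
By normality we may take $y=\gamma\gamma^*$. For $v\in H^{\ot3}$, the operator $r=\gamma_{134}^*v_{124}$ from leg 3 to leg 2 is a product of two Hilbert--Schmidt operators. Moreover, $\gamma_{134}^*V_{23}v_{124}=\Gamma'(r)$. So the two sides agree at $v$ by lemma \ref{inv}.

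Take $y=V_{12}^*zV_{12}$. Since $V_{12}^*V_{23}=V_{13}V_{23}V_{12}^*$, the claim gives
$$(\de\ot\io)T_2(z)=h_3\bigl(V_{23}^*\,(\de\ot\io\ot\io)(z)\,V_{23}\bigr).$$
The right hand side is invariant under conjugation by the unitaries of $M'\ot1\ot1$. So every spectral projection $e$ of $T_2(z)$ satisfies $(\de\ot\io)(e)\in M\ot M\ot B(H)$, that is, $e\in N\ot B(H)$. The statement about the values of $T$ follows from $T_2(z\ot1)=T(z)\ot1$.

Write $x=b^*b$. For $\eta\in D(Q)$, equation (\ref{G2}) gives
$$\langle b\,\zeta_2^*Vu_1\,Q\eta,\xi\rangle=\langle(b\ot1)V^*(u\ot G^*\zeta),\xi\ot I\eta\rangle .$$
Hence $\|b\,\zeta_2^*Vu_1Q\|_2=\|(b\ot1)V^*(u\ot G^*\zeta)\|$, which is (\ref{Tx}).

In particular, $T(1\ot\zeta\zeta^*)$ is bounded for $\zeta\in D(Q)$. So $T$ and $T_2$ are semifinite. Normality, faithfulness and the bimodule properties are clear from the definitions.
\end{demo}

\section{The Haar weights.}

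By (\ref{Tx}), a weight $\psi$ with $\psi T=\psi\ot h$ is right invariant. In this section we start from an arbitrary state and measure the failure of this equation by a cocycle. We then correct the state by showing that the cocycle is a coboundary.

\medskip

Fix a faithful normal state $\theta$ on $B(H)$. We use the same letter for its restriction to $N$, and we denote the modular group of this restriction by $\sigma$.

\begin{definition}
For $t\in\R$ we put $Z_t=(D\,\theta T:D\,(\theta\ot h))_t\in N\ot B(H)$.
\end{definition}

By (A2) and (A3),
\begin{equation}\label{Z1}
\de\sigma_t=\Ad Z_t\circ(\sigma_t\ot\tau_t)\de,\qquad Z_{s+t}=Z_s\,(\sigma_s\ot\tau_s)(Z_t).
\end{equation}

\begin{lemma}\label{coc}
We have $Z_t\in N\ot M$ and $(\io\ot\de)(Z_t)=(\de\ot\io)(Z_t)\,(Z_t)_{12}$.
\end{lemma}
\begin{demo}
Write $h$ as a sum of normal positive functionals and use (A4). On $N\ot B(H)\ot B(H)$ this gives
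$$(\theta\ot h)T_2=\theta T\ot h,\qquad \theta TT_2=(\theta\ot h\ot h)\circ\Ad(V_{13}^*V_{12}^*).$$
By lemma \ref{W}, $V_{12}V_{13}=W_{23}V_{12}W_{23}^*$, and $h\ot h$ is invariant under $\Ad W$. So $\theta TT_2=(\theta T\ot h)\circ\Ad W_{23}^*$. Therefore
$$(D\,\theta TT_2:D\,(\theta\ot h\ot h))_t=W_{23}(Z_t)_{12}W_{23}^* .$$
Compute the same cocycle by the chain rule, passing through $(\theta\ot h)T_2$. By (A2), the result is $(\de\ot\io)(Z_t)(Z_t)_{12}$.

Since $W\in B(H)\ot M$, comparing the two expressions shows that the last leg of $Z_t$ lies in $M$. Then $W_{23}(Z_t)_{12}W_{23}^*=(\io\ot\de)(Z_t)$.
\end{demo}

The next proof is modelled on the absorption argument for dominant cocycles of Connes \& Takesaki \cite{CT}.

\begin{proposition}\label{cob}
For every $t\in\R$ there is a unitary $u_t\in N$, unique up to a scalar, such that $\de(u_t)=Z_t(u_t\ot1)$. It can be chosen as a Borel function of $t$.
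\end{proposition}
\begin{demo}
Write $Z=Z_t$. By (\ref{Z1}), the map $\rho_t=\sigma_t\tau_{-t}:M\to N$ satisfies $\de\rho_t=\Ad Z\circ(\rho_t\ot\io)\de$. Put $X=(\rho_t\ot\io)(Y)$. From (\ref{Y}) and lemma \ref{coc} we get
\begin{align*}
(\de\ot\io)(X)&=Z_{12}X_{13}Y_{23}Z_{12}^*,\\
(\de\ot\io)(Z^*)&=Z_{12}Y_{23}^*Z_{13}^*Y_{23},\\
(\de\ot\io)(Y^*)&=Y_{23}^*Y_{13}^* .
\end{align*}
So the unitary $w_t=XZ^*Y^*\in N\ot B(H)$ satisfies $(\de\ot\io)(w_t)=Z_{12}(w_t)_{13}$. Every slice $u=(\io\ot\om)(w_t)$ therefore solves $\de(u)=Z(u\ot1)$.

Let $u,u'\in N$ be two solutions. Then $\de(u^*u')=u^*u'\ot1$, so $u^*u'$ is a scalar. By (\ref{Z1}), the element $x=\sigma_{-t}(uu^*)$ also satisfies $\de(x)=x\ot1$. So $uu^*$ is a scalar too. Hence the solutions are the multiples of one unitary.

Finally, $t\mapsto w_t$ is strongly continuous. Fix a dense sequence in $B(H)_*$, and obtain $u_t$ by normalizing the first non-zero slice of $w_t$ along this sequence.
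\end{demo}

\begin{proposition}
There is an n.s.f.\ weight $\psi$ on $N$ such that $\psi T=\psi\ot h$.
\end{proposition}
\begin{demo}
By (\ref{Z1}), $\de(\sigma_s(u_t)u_s)=Z_{s+t}\,(\sigma_s(u_t)u_s\ot1)$. So $u_{s+t}^*$ is a scalar multiple of $u_s^*\sigma_s(u_t^*)$. If $\nabla$ is the modular operator of $\theta$, this says that $t\mapsto u_t^*\nabla^{it}$ is a Borel projective representation of $\R$. By (A5), we can change the $u_t$ by scalars so that $(u_t^*)$ becomes a strongly continuous $\sigma$-cocycle.

By (A3), there is an n.s.f.\ weight $\psi$ on $N$ with $(D\psi:D\theta)_t=u_t^*$. The chain rule and (A2) give
$$(D\,\psi T:D\,(\psi\ot h))_t=\de(u_t^*)\,Z_t\,(u_t\ot1)=1 .$$
\end{demo}

\begin{theorem}\label{haar}
The pair $(M,\de)$ is a locally compact quantum group.
\end{theorem}
\begin{demo}
Take $x\in N^+$ with $\psi(x)<\infty$. Evaluate $\psi T=\psi\ot h$ at $x\ot\zeta\zeta^*$, and use (\ref{Tx}) and $h(\zeta\zeta^*)=\|G^*\zeta\|^2$. We get
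$$\psi(\eta_2^*\de(x)\eta_2)=\psi(x)\,\|\eta\|^2$$
for all $\eta$ in the range of $G^*$, which is dense. The left hand side is a lower semi-continuous quadratic form in $\eta$. So it is bounded, and the equality holds for all $\eta$. Because of the amplification, every element of $M_*^+$ is a vector functional. So $\psi$ is right invariant.

For a unit vector $\eta$, the elements $\eta_2^*\de(x)\eta_2$ belong to $M$ by the definition of $N$. They have finite weight, and they increase to 1 when $x$ does. So the restriction of $\psi$ to $M$ is semifinite. It is a right Haar weight, and its composition with $R$ is a left Haar weight.
\end{demo}

\section{The characterization of locally compact quantum groups.}

In this last section we collect the results. Again $V$ denotes an arbitrary multiplicative unitary, not an amplification.

\begin{theorem}
The four conditions of the main theorem are equivalent. They hold if and only if $V$ has continuous legs.
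\end{theorem}
\begin{demo}
We saw in section 1 that $V$ has continuous legs under condition 1 and under condition 2. Condition 3 implies condition 2 by (A6).

Suppose that $V$ has continuous legs. Then condition 3 holds by theorem \ref{mod}. By theorem \ref{haar}, $(M,\de)$ is a locally compact quantum group. The unitary $V\in B(H)\ot M$ is a corepresentation which implements $\de$. So condition 4 holds by (A7).

Suppose that condition 4 holds. The pentagon equation for $V$ says that $(\hat\pi\ot\io)(V_0)$ and $\pi$ form a covariant pair. So condition 1 holds by (A7).
\end{demo}

With proposition \ref{semi}, this settles the implication between semi-regularity and manageability that is not disproved in \cite{BSV}. Modularity is the right form of the conclusion, since the natural unitaries of the quantum $ax+b$ and $az+b$ groups are modular but not manageable \cite{SW}.

\begin{corollary}
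A semi-regular multiplicative unitary is modular after amplification, and it comes from a locally compact quantum group. The regular representation of this quantum group is a manageable unitary with isomorphic legs.
\end{corollary}

Under condition 4, $\pi$ identifies the reduced C$^*$-algebra of the quantum group with $A$. So the results of \cite{KV1,KV2} apply to $(A,\de)$.

\begin{corollary}
Let $V$ be well-behaved, regular, semi-regular, manageable or modular. Then $(A,\de)$ is a reduced C$^*$-algebraic quantum group. In particular, it has faithful left and right invariant KMS-weights, which are unique up to a scalar.
\end{corollary}

\section{Appendix: results quoted from the literature.}

In this section we state the results that were used without proof. A general reference for (A2), (A3) and (A4) is \cite{Str}.

\begin{description}
\item[(A1)] (Lomonosov \cite{L}.) Let $\cA$ be an algebra of bounded operators on a Banach space, such that $\cA x$ is dense for every $x\ne0$. If $\Theta$ is a non-zero compact operator, then $\Phi\Theta$ has a non-zero fixed vector for some $\Phi\in\cA$.

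\item[(A2)] (Haagerup \cite{H}.) Let $E$ be an n.s.f.\ operator valued weight onto a von Neumann subalgebra $N_0$, and let $\theta,\psi$ be n.s.f.\ weights on $N_0$. Then $\theta E$ and $\psi E$ are n.s.f. The modular group of $\theta E$ restricts to that of $\theta$, and $(D\,\psi E:D\,\theta E)_t=(D\psi:D\theta)_t$.

\item[(A3)] (Connes \cite{C}.) The map $\psi\mapsto(D\psi:D\theta)$ is a bijection from the n.s.f.\ weights onto the strongly continuous unitary cocycles for the modular group of $\theta$. This cocycle intertwines the two modular groups and satisfies the chain rule. It is compatible with tensor products.

\item[(A4)] If two n.s.f.\ weights are sums $\sum\om_i$ and $\sum\om_j'$ of normal positive functionals, then their tensor product is $\sum\om_i\ot\om_j'$.

\item[(A5)] (See \cite{Var}.) A Borel projective unitary representation of $\R$ on a separable Hilbert space becomes a strongly continuous one-parameter group after multiplication by scalars of modulus one.

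\item[(A6)] (Theorem 2.3 of \cite{SW}.) If $V$ is modular, then $A$ and $\Ah$ are C$^*$-algebras and $V\in M(\Ah\ot A)$. Manageable unitaries are modular.

\item[(A7)] (Section 2 of \cite{BSV}, in particular the remark after definition 2.4, corollary 2.7 and remark 2.8.) Let $(M,\de)$ be a locally compact quantum group with right regular representation $V_0$. Let $\pi$ be a faithful normal representation of $M$ on $H$, and $X\in B(H)\ot M$ a unitary corepresentation. Assume that the pair is covariant:
$$(\pi\ot\io)\de(x)=X(\pi(x)\ot1)X^*\qquad(x\in M).$$
Then $X$ is stably isomorphic to $V_0$. So $X=(\hat\pi\ot\io)(V_0)$ for a faithful normal representation $\hat\pi$ of the first leg. Moreover, $V=(\hat\pi\ot\pi)(V_0)$ is multiplicative and $[\cC(V)]$ is a C$^*$-algebra.
\end{description}

\end{document}
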